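\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\dv}{div}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}

\begin{document}

\title[Zero-Cycles on Cubic Hypersurfaces]{Finite Generation of the Chow Group
of Zero-Cycles on Cubic Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{cubic hypersurfaces, zero-cycles, Chow groups, Bass conjecture}
\subjclass[2020]{Primary 14C25, Secondary 14G25, 14G20, 14J70}

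\begin{abstract}
The Chow group $\CH_0(X)$ of a smooth projective variety $X$ over a number
field is conjectured to be finitely generated. For cubic curves this follows
from the Mordell--Weil theorem, and for cubic surfaces it was proved by
Colliot-Th\'el\`ene (1983). We prove it for smooth cubic hypersurfaces of every
dimension that have a rational point, or merely a local point at each place
above $3$. For cubic threefolds it follows that the whole Chow ring and the
Grothendieck group are finitely generated. The main new ingredient is a bound
over $p$-adic fields, valid for every $p$ and every type of reduction: if $X$
has a point then there are at most $36$ classes of degree zero. The proofs use
secant and tangent constructions to bring zero-cycles onto suitable cubic
surfaces.
\end{abstract}
\maketitle

\section{Introduction}

Let $X \subset \PP^{n+1}$ be a smooth cubic hypersurface of dimension $n$ over a
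number field $k$. A zero-cycle on $X$ is a finite integral combination of closed
points. We write $\CH_0(X)$ for the group of zero-cycles modulo rational
equivalence, and $A_0(X)$ for the subgroup of classes of degree $0$. For $n=1$
the Mordell--Weil theorem shows that $\CH_0(X)$ is finitely generated, and
Bass's conjecture on $K_0$ predicts the same for all $n$. For $n \ge 2$ the
group $A_0(X)$ is killed by $6$, so the prediction is that it is finite.
Colliot-Th\'el\`ene \cite{CT83} proved this for $n=2$, building on work of Bloch
\cite{Bloch}. He asks \cite[Questions 11.5 and 11.6]{CT11} whether finiteness
persists for rationally connected varieties of higher dimension, over $p$-adic
fields and over finitely generated fields.

\begin{thm}\label{thm:main}
Let $X$ be a smooth cubic hypersurface of dimension $n \ge 3$ over a number
field $k$. Suppose $X(k_v) \ne \emptyset$ for every place $v$ above $3$. Then
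$A_0(X)$ is finite, and so $\CH_0(X)$ is finitely generated. If $n=3$ then the
Chow ring of $X$ and $K_0(X)$ are finitely generated abelian groups.
\end{thm}

The hypothesis holds whenever $X$ has a rational point, and it is automatic for
$n \ge 8$ by \cite{Lewis}. It is needed only for the $3$-primary part of
$A_0(X)$. We have not been able to remove it for $3 \le n \le 7$.
Theorem~\ref{thm:main} is deduced from a local and a global statement.

\begin{thm}\label{thm:local}
Let $X$ be a smooth cubic hypersurface of dimension $n \ge 3$ over a local field
$K$ of characteristic $0$. The $2$-primary part of $A_0(X)$ has order at most
$4$. If $X(K) \ne \emptyset$ then the order of $A_0(X)$ divides $36$.
\end{thm}

\begin{thm}\label{thm:hasse}
Let $X$ be a smooth cubic hypersurface of dimension $n \ge 3$ over a number
field $k$, with or without local points. There is a finite set $\Sigma$ of
places of $k$ such that $A_0(X) \to \prod_{v \in \Sigma} A_0(X_{k_v})$ is
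injective.
\end{thm}

Over a $p$-adic field, $A_0(X)$ is known to vanish if $X$ has good reduction
\cite{Madore,KS} or if $n \ge 10$ \cite{Madore}. Its prime-to-$p$ part is finite
by a theorem of Saito and Sato \cite{SS}, which leaves out the $2$-primary part
for $p=2$ and the $3$-primary part for $p=3$. Our proof of
Theorem~\ref{thm:local} uses no integral model of $X$. For the local--global
problem over global function fields we refer to Tian and Xu \cite{TX}.

\subsection{Notation}
Unless we say otherwise, fields have characteristic $0$ and $X$ is a smooth cubic
hypersurface of dimension $n \ge 3$, with equation
\[
F(x_0,\dotsc,x_{n+1})=0.
\]
We write $h \in \CH_0(X)$ for the class of the intersection of $X$ with a line;
it has degree $3$. Rational equivalence is denoted by $\sim$. For a finite
extension $L/K$ we write $\Nm_{L/K}$ for the push-forward
$\CH_0(X_L) \to \CH_0(X_K)$. A closed point with residue field $L$ is the norm
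of an $L$-point. If $V$ is a variety over a number field and $v$ is a place, then
$V_v$ is its base change to the completion. The Weyl group of $E_6$ is denoted by
$W$, and its order $51840$ by $N_0$.

\subsection{A sketch of the proof of Theorem~\ref{thm:main}}
Suppose first that the ground field is local, and let $\ell$ be $2$ or $3$. To
study the $\ell$-primary part of $A_0(X)$ we may make extensions of degree prime
to $\ell$. After doing so, secant lines and tangent twisted cubics express every
zero-cycle in terms of rational points. Any three differences $P_i-O$ of rational
points then lie on one cubic surface $S \subset X$, and $A_0(S)$ needs at most
two generators. This gives Theorem~\ref{thm:local}.

Now let $z$ be a cycle over a number field which is trivial at the places in
$\Sigma$. By an approximation argument we write $z$ in terms of triples of points
defined over extensions $L/k$. We arrange that, at each place above $\Sigma$, the
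plane of each triple lies in a $\PP^3$ that cuts out a surface with $27$ rational
lines. Through such a plane we find a surface section over $L$ which has Galois
group $W$, and on which the triple is everywhere locally equivalent to $h$.
Rational equivalence on such a surface satisfies the Hasse principle, and
Theorem~\ref{thm:hasse} follows.

\section{Some Results on Cubic Surfaces}

\subsection{Zero-Cycles}
Let $S$ be a smooth cubic surface over a field $K$. Let
$M=\Pic(S_{\overline{K}})$, and let $T$ be the $K$-torus with character group
$M$. The absolute Galois group acts on $M$ through a subgroup of $W$, which we
call the Galois group of $S$. We shall need the following theorem
\cite{Bloch,CTS,CT83}.

\begin{thm}[Bloch, Colliot-Th\'el\`ene, Sansuc]\label{thm:CT}
There is a homomorphism $A_0(S) \to H^1(K,T)$, compatible with extension of $K$,
which is injective if $K$ is a local field or a number field. If $K$ is $p$-adic
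then a class in $A_0(S)$ that pairs trivially with $\Br(S)$ is zero.
\end{thm}

We also need the main result of \cite{SD}.

\begin{thm}[Swinnerton-Dyer]\label{thm:SD}
The group $H^1(K,M)$ is isomorphic to one of $0$, $\Z/2$, $\Z/3$, $(\Z/2)^2$,
$(\Z/3)^2$.
\end{thm}

\begin{cor}\label{cor:rank}
If $K$ is a local field then $A_0(S)$ is generated by two elements.
\end{cor}
\begin{proof}
It embeds in $H^1(K,T)$, which is dual to $H^1(K,M)$ by Tate--Nakayama duality.
\end{proof}

\subsection{Surfaces with Full Galois Group}
The next lemma is an analogue of the Hasse principle for generic tori, for which
see \cite{Vos}.

\begin{lem}\label{lem:weyl}
Suppose $K$ is a number field and $S$ has Galois group $W$. Then
$A_0(S) \to \prod_v A_0(S_v)$ is injective.
\end{lem}
\begin{proof}
By Theorem~\ref{thm:CT} it suffices to show that
$H^1(K,T) \to \prod_v H^1(K_v,T)$ is injective. By a theorem of Tate
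\cite[Section 6.3]{PR}, its kernel is dual to the group of classes in $H^2(W,M)$
that vanish on all decomposition groups. By Chebotarev's theorem such a class
vanishes on all cyclic subgroups. Represent it by an extension
\[
0 \to M \to \widetilde{W} \to W \to 1.
\]
Each simple reflection $s_i$, with root $\alpha_i$, lifts to an involution
$t_i \in \widetilde{W}$. For $i \ne j$ let $m_{ij}$ be the order of $s_is_j$, and
put $c=(t_it_j)^{m_{ij}} \in M$. Conjugation by $t_i$ or by $t_j$ inverts
$t_it_j$, so $s_ic=s_jc=-c$. Hence $c \in \Q\alpha_i \cap \Q\alpha_j=0$. Thus the
$t_i$ satisfy the Coxeter relations, and the extension splits.
\end{proof}

\subsection{Mild Reduction}
Call a cubic surface over a field of characteristic $\ne 2,3$ \emph{mild} if its
geometric singular locus consists of $a$ points of type $A_1$ and $b$ points of
type $A_2$, where
\[
\frac{a}{2}+\frac{2b}{3}<2.
\]
In particular smooth surfaces are mild. The argument with residues below is a
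standard one; compare \cite{Bright}.

\begin{lem}\label{lem:mild}
Let $K$ be a $p$-adic field with $p>3$. Let $\cS \subset \PP^3_{\cO_K}$ be a cubic
with smooth generic fibre $S$ and mild special fibre $S_0$. Let $z$ be a
zero-cycle of degree $0$ on $S$ whose points specialize to smooth points of
$S_0$. Then $z \sim 0$.
\end{lem}
\begin{proof}
Let $U$ be the smooth locus of $S_0$, and $\overline{U}$ its base change to the
algebraic closure. Then $\Pic(\overline{U})$ is the quotient of the Picard group
of the minimal resolution by the lattice $R$ spanned by the exceptional curves.
Suppose it has a non-zero torsion element. This is represented by a divisor class
$x$ lying in the dual lattice of $R$ but not in $R$. Changing $x$ by an element of
$R$, we may suppose that $0<-x^2 \le a/2+2b/3<2$. However, $x$ is orthogonal to
the canonical class, so $x^2$ is even. Therefore $\Pic(\overline{U})$ is
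torsion-free. The units on $\overline{U}$ are constant, as $S_0$ is normal. It
follows that $H^1(\overline{U},\Z/m)=0$ for all $m$ prime to $p$.

Let $\beta \in \Br(S)$. By Theorem~\ref{thm:CT} we must show that $\beta(z)=0$,
and we may change $\beta$ by a class from $\Br(K)$. The quotient $\Br(S)/\Br(K)$
embeds in $H^1(K,M)$, so by Theorem~\ref{thm:SD} we may suppose that $\beta$ has
order $m$ prime to $p$. Its residue along the special fibre lies in
$H^1(U,\Z/m)$, and by the above it comes from the residue field of $K$. After
subtracting a constant class we may suppose that the residue vanishes. By purity,
$\beta$ then extends to the smooth locus of $\cS$ over $\cO_K$. Each point $P$ of
$z$ extends to an $\cO_{K(P)}$-point of this locus, and $\Br(\cO_{K(P)})=0$. Thus
$\beta(z)=0$.
\end{proof}

\section{Finiteness over Local Fields}

\subsection{Secants and Tangents}
The following is well known.

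\begin{lem}\label{lem:six}
Over any field $K$, the group $A_0(X)$ is killed by $6$.
\end{lem}
\begin{proof}
Let $P \in X(K)$. In affine coordinates centred at $P$ the equation of $X$ is
$f_1+f_2+f_3=0$ with $f_i$ homogeneous of degree $i$. The forms $f_1$, $f_2$ have
a non-trivial common zero over an extension of degree at most $2$. The
corresponding line either meets $X$ in $3P$ or lies in $X$, and in both cases
$3P \sim h$ over that extension. Hence $6P \sim 2h$ over $K$. Taking norms gives
$6z \sim 2\deg(z)h$ for every zero-cycle $z$.
\end{proof}

The next lemma is a residuation argument of the kind used by Coray \cite{Coray}.

\begin{lem}\label{lem:residual}
Suppose $X(K)$ is Zariski dense, and let $P$ be a closed point of $X$.
\begin{enumerate}
\item[(i)] If $P$ has degree $2$ then $P$ is equivalent to an integral
combination of rational points.
\item[(ii)] If $P$ has degree $3$ then $2P$ is equivalent to an integral
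combination of rational points.
\end{enumerate}
\end{lem}
\begin{proof}
A tangent line at a rational point shows that $h$ is a combination of rational
points. Suppose that the geometric points of $P$ lie on a line, necessarily
defined over $K$. If the line lies in $X$ then $P$ is equivalent to a multiple of
a rational point. If not then $h-P$ is zero or the class of a rational point. This
proves (i), and (ii) in the collinear case.

Now let $P$ have degree $3$, and let its geometric points be given by conjugate
and linearly independent vectors $w_1$, $w_2$, $w_3$. Choose a $K$-vector $O$ with
$F(O)=0$ that lies neither in their span nor in any of the three tangent
hyperplanes. Let $\theta_1$, $\theta_2$, $\theta_3$ be the corresponding
conjugates of a generator of $K(P)/K$. For $c_0 \in K$, and for $c \in K(P)$ with
conjugates $c_1$, $c_2$, $c_3$, put
\[
\gamma(t)=c_0O+\sum_{i=1}^3 \frac{c_iw_i}{t-\theta_i}.
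\]
The function $F(\gamma(t))$ has at most a simple pole at $\theta_i$ provided that
\[
\nabla F(w_i) \cdot \Bigl(c_0O+\sum_{j \ne i}
\frac{c_jw_j}{\theta_i-\theta_j}\Bigr)=0.
\]
These three conditions are conjugate. They amount to three $K$-linear equations on
the $4$-dimensional space $K \oplus K(P)$, so they have a non-zero solution. We
have $c \ne 0$ since $\nabla F(w_i) \cdot O \ne 0$. Thus $\gamma$ defines a
$K$-morphism $\PP^1 \to \PP^{n+1}$ that sends the closed point
$\Theta=\{\theta_1,\theta_2,\theta_3\}$ to $P$. It has degree $3$ if $c_0 \ne 0$
and degree $2$ if $c_0=0$.

If the image of $\gamma$ lies in $X$ then $P \sim 3\gamma(\infty)$. Otherwise
$\gamma^*X \ge 2\Theta$. When $c_0=0$ this gives $2P \sim 2h$. When $c_0 \ne 0$ we
have $\gamma(\infty)=O$, and so $2P+O+R \sim 3h$ with $R$ effective of degree $2$.
We conclude by (i).
\end{proof}

\begin{lem}\label{lem:special}
Let $\ell \in \{2,3\}$. Suppose the absolute Galois group of $K$ is a pro-$\ell$
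group and $X(K)$ is Zariski dense. Then $\CH_0(X) \otimes \Z_{(\ell)}$ is
generated over $\Z_{(\ell)}$ by rational points.
\end{lem}
\begin{proof}
We show by induction on $[L:K]$ that $\Nm_{L/K}(P)$ lies in the span of $X(K)$
for every $P \in X(L)$. If $L \ne K$ then there is an intermediate field $L'$ with
$[L:L']=\ell$. The cycle $\Nm_{L/L'}(P)$ is either $\ell$ times a rational point
or a closed point of degree $\ell$ on $X_{L'}$. By Lemma~\ref{lem:residual} it is
a $\Z_{(\ell)}$-combination of points of $X(L')$, and the inductive hypothesis
applies to these.
\end{proof}

\subsection{The Bound}
\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $\ell \in \{2,3\}$, and suppose $X(K) \ne \emptyset$ if $\ell=3$. By
Lemma~\ref{lem:six} it is enough to show that $A_0(X)/\ell$ has dimension at most
$2$ over $\F_\ell$. Let $\widetilde{K}$ be the fixed field of a Sylow pro-$\ell$
subgroup of the absolute Galois group of $K$. It is a union of extensions of
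degree prime to $\ell$, so $A_0(X)/\ell$ embeds in
\[
G:=A_0(X_{\widetilde{K}})/\ell .
\]
There is a point $O \in X(\widetilde{K})$; for $\ell=2$ this is because $h$ has
odd degree. By the implicit function theorem $X(\widetilde{K})$ is Zariski dense.
Lemma~\ref{lem:special} now shows that $G$ is spanned by the classes $P-O$ with
$P \in X(\widetilde{K})$. It remains to show that any three of these are linearly
dependent.

Let $P_0=O$, $P_1$, $P_2$, $P_3$ be defined over a finite extension
$K' \subset \widetilde{K}$ of $K$. The $R$-equivalence classes of $X(K')$ are open
\cite{Kollar}, so a small perturbation of a point does not change its class in
$\CH_0(X_{K'})$. A non-empty open subset of $X(K')^4$ is Zariski dense in $X^4$.
By Bertini's theorem we may therefore suppose that the $P_i$ span a $\PP^3$ which
meets $X$ in a smooth surface $S$. By Corollary~\ref{cor:rank} the three classes
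$P_i-P_0$ are linearly dependent in $A_0(S)/\ell$, and hence in $G$.
\end{proof}

When $X$ has no local point we use the following result. It is proved in \cite{SS}
for varieties with a suitable regular model, and the general case follows by
alterations; see \cite[Section 6]{BK}.

\begin{thm}[Saito and Sato]\label{thm:SS}
Let $V$ be a smooth projective variety over a $p$-adic field, and let $\ell \ne p$
be a prime. Then $\CH_0(V)/\ell$ is finite.
\end{thm}

\section{An Approximation Theorem for Zero-Cycles}

In this section $k$ is a number field, $\Sigma$ is a non-empty finite set of
places, and $V$ is any smooth, projective, geometrically integral $k$-variety of
positive dimension. We show that local divisibility of a zero-cycle can be
realized on a single curve defined over $k$. This will allow us to approximate
local cycles inside a linear system, a technique that goes back to Salberger
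\cite{Salberger}.

\begin{prop}\label{prop:curve}
Let $N \ge 1$, and let $z \in \CH_0(V)$ belong to $N\CH_0(V_v)$ for all
$v \in \Sigma$. Let $\Xi$ be a finite set of closed points of $V$. Then there are a
smooth, projective, geometrically integral curve $C/k$, a morphism
$\iota : C \to V$ and a divisor $D$ on $C$ such that
\begin{enumerate}
\item[(i)] $\iota_*D$ represents $z$;
\item[(ii)] $D \in N\Pic(C_v)$ for all $v \in \Sigma$;
\item[(iii)] each point of $\Xi$ lifts to a point of $C$ with the same residue
field.
\end{enumerate}
\end{prop}

We say that a sequence of effective zero-cycles of fixed degree converges at $v$
if their geometric points, listed with multiplicity, can be numbered so as to
converge in $V(\overline{k_v})$.

\begin{lem}\label{lem:limits}
For each $v \in \Sigma$ let $r_v$ be a rationally trivial zero-cycle on $V_v$.
There are sequences $A_m$, $B_m$ of effective zero-cycles on $V$, with
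$A_m \sim B_m$, which converge at each $v \in \Sigma$ to cycles $A_v$, $B_v$
satisfying $A_v-B_v=r_v$.
\end{lem}
\begin{proof}
The statement is additive in $(r_v)$. We may thus suppose that $r_v=0$ except at
one place $u$, and that $r_u$ is the image of $\dv(f)$ under a morphism
$\Gamma \to V_u$, where $f$ is a function on a smooth projective curve $\Gamma$.
For some $s \ge 3$ this morphism lifts to an embedding of $\Gamma$ in $Y_u$, where
$Y=V \times \PP^s$. Let $d=\dim Y$ and fix a projective embedding of $Y$.

Take $d-1$ general forms of large degree that vanish on $\Gamma$. They cut out on
$Y_u$ a reduced curve $\Gamma \cup \Gamma'$, and we can arrange that $\Gamma'$
misses any given finite subset of $\Gamma$. Make two such choices, so that the
finite schemes $\Gamma \cap \Gamma'_1$ and $\Gamma \cap \Gamma'_2$ are disjoint
from each other and from $\dv(f)$. By the Chinese remainder theorem $f=f_1f_2$,
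where $f_i$ restricts to $1$ on $\Gamma \cap \Gamma'_i$. Treating the two factors
separately, we may suppose that $f$ restricts to $1$ on $\Gamma \cap \Gamma'$.

Now $f$ and the constant function $1$ on $\Gamma'$ glue to a rational function on
$\Gamma \cup \Gamma'$. Write it as $G/H$, where $G$ and $H$ are forms of equal
degree that vanish on no component. Together with our $d-1$ forms, $G$ and $H$ cut
out two complete intersection zero-cycles on $Y_u$ whose difference is $\dv(f)$.
At each other place in $\Sigma$ choose any forms of the same degrees that meet
properly, with $G=H$. By weak approximation there is a sequence of systems of
forms over $k$ that converges to all these local systems. Far enough along the
sequence they cut out pairs of rationally equivalent zero-cycles on $Y$. These
converge to the local pairs, since zero-dimensional complete intersections form a
finite flat family. We let $A_m$, $B_m$ be their images in $V$.
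\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:curve}]
Represent $z$ by a cycle. For $v \in \Sigma$ there are cycles $y_v$ and
$r_v \sim 0$ with $z+r_v=Ny_v$. Add the positive and negative parts of $z$ to the
cycles $A_m$ and $B_m$ of Lemma~\ref{lem:limits}. We obtain effective cycles
$P_m^{\pm}$ on $V$ with $P_m^+-P_m^- \sim z$, converging at each $v \in \Sigma$ to
cycles $P_v^{\pm}$ that satisfy
\begin{equation}\label{eqn:limit}
P_v^+-P_v^-=Ny_v .
\end{equation}
Write $P_m^{\pm}=\varphi_{m*}[T_m^{\pm}]$, where $T_m=T_m^+ \sqcup T_m^-$ is a
finite \'etale $k$-scheme and $\varphi_m : T_m \to V$ is a morphism. There are only
finitely many \'etale $k_v$-algebras of given degree, and $V$ is proper. After
passing to a subsequence we may therefore identify $T_m^{\pm} \otimes k_v$ with
fixed schemes $T_v^{\pm}$, and suppose that $\varphi_m$ converges to a morphism
$\varphi_v$ from $T_v=T_v^+ \sqcup T_v^-$ to $V_v$.

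Choose an embedding $\theta_v : T_v \to \Aff^1$. For $\varepsilon \in k_v^*$ let
$Z_v(\varepsilon)$ and $Z_v^{\pm}(\varepsilon)$ be the images of $T_v$ and
$T_v^{\pm}$ under the embedding $(\varphi_v,\varepsilon\theta_v)$ into
$V_v \times \Aff^1$. They have flat limits $Z_v(0)$, $Z_v^{\pm}(0)$. Indeed, if a
geometric point $x$ has multiplicity $a^{\pm}$ in $P_v^{\pm}$, then on the line
$\{x\} \times \Aff^1$ the limits are given by $t^{a^++a^-}=0$ and $t^{a^{\pm}}=0$.
In particular $Z_v(0)$ has embedding dimension at most $1$.

Fix a projective embedding of $V \times \PP^1$ and a large integer $e$. Let $\cH$ be
the $k$-scheme that parametrizes the following data: subschemes
$Z^{\pm} \subset Z \subset V \times \Aff^1$ of the above lengths, and $\dim V$ forms
of degree $e$ that vanish on $Z$ and on $\Xi \times \{\infty\}$ and cut out a smooth
curve $C \subset V \times \PP^1$. Such a curve is geometrically integral. By the
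Bertini theorem of Altman and Kleiman \cite{AK}, there is a point
$\eta_v \in \cH(k_v)$ whose subschemes are $Z_v^{\pm}(0) \subset Z_v(0)$. By
\eqref{eqn:limit}, the divisor $Z^+-Z^-$ on the corresponding curve is $N$ times a
divisor.

We claim that $Z^+-Z^- \in N\Pic(C)$ at all points of $\cH(k_v)$ near $\eta_v$. Let
$H$ be the hyperplane class and $g$ the genus. At $\eta_v$ we can write
$Z^+-Z^- \sim N(E-jH)$ with $E$ effective of degree $a>2g-2$. The rule
$E \mapsto N(E-jH)$ defines a smooth morphism from the $a$-th symmetric power of
the universal curve over $\cH$ to its relative Picard scheme. A smooth morphism is
open on $k_v$-points, and the claim follows.

Choose small $\varepsilon_v \ne 0$, then a large $m$, and then a function $\theta$
on $T_m$ that is close to $\varepsilon_v\theta_v$ for all $v \in \Sigma$. Then
$(\varphi_m,\theta)$ is an embedding, and the images $Z^{\pm} \subset Z$ of
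$T_m^{\pm} \subset T_m$ are as close as we please to $Z_v^{\pm}(0) \subset Z_v(0)$.
As $e$ is large, the forms that vanish on $Z$ and on $\Xi \times \{\infty\}$ make up
a vector bundle over the Hilbert scheme. By weak approximation in the fibre over
$Z$ we obtain a point of $\cH(k)$ close to every $\eta_v$. Let $C$ be its curve,
$\iota$ the projection to $V$, and $D=Z^+-Z^-$.
\end{proof}

\section{Surfaces Through a Plane}

Let $\Pi \subset \PP^{n+1}$ be a plane. Choose coordinates $x=(x_0,x_1,x_2)$ and
$y=(y_0,\dotsc,y_{n-2})$ so that $\Pi$ is given by $y=0$. The $3$-dimensional
linear spaces that contain $\Pi$ are parametrized by $b \in \PP^{n-2}$. The
section of $X$ corresponding to $b$ is
\begin{equation}\label{eqn:section}
S_b \; : \; F(x,tb)=c(x)+t\,q_b(x)+t^2\,l_b(x)+t^3d_b=0,
\end{equation}
where $c$, $q_b$, $l_b$ have degrees $3$, $2$, $1$, and $q_b$ depends linearly on
$b$. As $X$ is smooth, the conics $q_b=0$ have no common point at which $\nabla c$
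vanishes.

\subsection{Arbitrary Planes}
A plane may reduce modulo a prime to a very special plane, even to one contained
in $X$. To allow for this, let $c'$ be any non-zero cubic form in $x$. We put
$S'_b=S_b$ if $c \ne 0$, and we let $S'_b$ be the surface $c'(x)+t\,q_b(x)=0$ if
$c=0$.

\begin{lem}\label{lem:general}
For general $b$ the surface $S'_b$ is mild, and its singular locus misses any given
finite subset of $\Pi$.
\end{lem}
\begin{proof}
Suppose $c \ne 0$. By Bertini's theorem a general $S_b$ is smooth away from $\Pi$.
A point of $\Pi$ is singular on $S_b$ exactly when $\nabla c$ and $q_b$ vanish
there, and at any given point this fails for general $b$. So a general $S_b$ is
smooth if $c$ is squarefree. Otherwise $c=\lambda^ec_1$, where $\lambda$ is linear,
$e \in \{2,3\}$ and $\lambda \nmid c_1$. The $q_b$ have no base point on the line
$\lambda=0$. A general one therefore has two simple zeros on it, at which
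$c_1 \ne 0$. Near either zero the equation is $\lambda^ec_1+tu=0$, where $\lambda$,
$t$, $u$ are local coordinates. The singularities are thus $2A_1$ or $2A_2$.

Suppose $c=0$. The conics $q_b=0$ now have no base point at all. A general one is
smooth, misses the given finite set, and is transversal to the reduced curve
underlying $c'=0$. The surface has a node at $x=0$. At any other singular point we
have $q_b=c'=0$ and $\nabla c'+t\nabla q_b=0$. By transversality this forces $t=0$
and $\nabla c'=0$. So such points occur only on a multiple line of $c'$, and they
are described as before. The singularities are $A_1$, $3A_1$ or $A_1+2A_2$. All
these surfaces are mild.
\end{proof}

\begin{lem}\label{lem:almostall}
Let $X$ be defined over a number field $k$. There is a finite set $\Sigma$ of places
of $k$, containing the archimedean places and those above $6$, with the following
property. Let $K$ be a finite extension of $k_v$ with $v \notin \Sigma$. Let $\Pi$ be
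a plane over $K$ meeting $X$ in a smooth curve, and let $\Delta$, $\Delta'$ be
effective divisors of degree $3$ on that curve. Then for all $b$ in a non-empty open
subset of $\PP^{n-2}(K)$, the surface $S_b$ is smooth and $\Delta \sim \Delta'$ on
$S_b$.
\end{lem}
\begin{proof}
First choose $\Sigma$ so that $F$ is integral and has smooth reduction outside
$\Sigma$. There is a scheme of finite type over the $\Sigma$-integers that
parametrizes a system of coordinates $(x,y)$, a non-zero cubic form $c'$, and six
points of the plane $y=0$. Given such data, call $b$ \emph{good} if $S'_b$ is mild
and none of the six points is singular on it. This is a constructible condition,
since the points of type $A_1$ and $A_2$ are those where the singular scheme has
length $1$ and $2$. By Lemma~\ref{lem:general}, the good $b$ are Zariski dense at
every geometric point of characteristic $0$ of the parameter scheme. After
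enlarging $\Sigma$, the same holds at all its geometric points. By Noetherian
induction there is a $\delta$ such that the remaining $b$ always lie on a
hypersurface of degree at most $\delta$. Enlarge $\Sigma$ so that the residue fields
outside $\Sigma$ have more than $\delta$ elements. Then there is always a good $b$
with coordinates in the residue field.

Now let $K$ and $\Pi$ be as in the statement, and let $\pi$ be a uniformizer. We can
choose the coordinates $(x,y)$ by a change of variables that is invertible over
$\cO_K$. Write $c=\pi^rc'$ with $c'$ primitive. For a primitive vector $b$, the form
\[
\pi^{-r}F(x,\pi^rtb)=c'(x)+t\,q_b(x)+\pi^rt^2\,l_b(x)+\pi^{2r}t^3d_b
\]
defines a model of $S_b$. Its special fibre is the surface $S'_b$ attached to the
reduced data. Take the six points to be the reductions of the geometric points of
$\Delta+\Delta'$. The $b$ with good reduction form a non-empty open subset of
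$\PP^{n-2}(K)$, and $S_b$ is smooth for $b$ in a non-empty Zariski open set. On the
intersection Lemma~\ref{lem:mild} applies.
\end{proof}

\subsection{General Planes}
Call $\Pi$ \emph{general} if, over the algebraic closure, it is the axis of a
Lefschetz pencil on a smooth threefold section $X \cap \PP^4$. The general planes
form a Zariski dense open subset of the Grassmannian. If $\Pi$ is general then
$\Pi \cap X$ is a smooth curve. Moreover, the lines $\Lambda \subseteq \PP^{n-2}$
for which $(S_b)_{b \in \Lambda}$ is such a pencil form a non-empty Zariski open
set. We call these \emph{Lefschetz lines}.

\begin{lem}\label{lem:monodromy}
The geometric monodromy group of the $27$ lines on $S_b$, as $b$ runs along a
Lefschetz line, is $W$.
\end{lem}
\begin{proof}
This is classical. Let $Y$ be the threefold. The vanishing cycles generate the
kernel of $H_2(S_b,\Z) \to H_2(Y,\Z)=\Z$, which is the root lattice $E_6$, and the
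monodromy group is generated by the reflections in them
\cite[Chapters 2 and 3]{Voisin}. It is therefore the Weyl group of a root subsystem
that spans this lattice. A simply laced root system contains all the roots of the
lattice it spans, so the subsystem is $E_6$.
\end{proof}

\section{A Triviality Criterion}

From now on $X$ is defined over a number field $k$, and $\Sigma$ is as in
Lemma~\ref{lem:almostall}. Call a plane $\Pi$ over a local field $K$ \emph{split}
if, for some $b \in \PP^{n-2}(K)$, the surface $S_b$ is smooth and its $27$ lines
are defined over $K$. The same then holds for all nearby $b$, since the lines form
a finite \'etale cover. Such surfaces are $K$-rational, and so $A_0(S_b)=0$.

\begin{prop}\label{prop:triple}
Let $L/k$ be a finite extension. Let $\Pi$ be a general plane over $L$ that is split
at every place of $L$ above $\Sigma$. Then every effective divisor $\Delta$ of degree
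$3$ on $\Pi \cap X$ has class $h$ in $\CH_0(X_L)$.
\end{prop}
\begin{proof}
Let $E=\Pi \cap X$, and let $\Delta'$ be the intersection of $E$ with an $L$-line in
$\Pi$. Fix coordinates over $L$ as in \eqref{eqn:section}. Choose an $L$-point $b_0$
on a Lefschetz line such that $S_{b_0}$ is smooth. Let $\Sigma_1$ be a finite set of
places of $L$ that contains those above $\Sigma$. We take it so large that, outside
$\Sigma_1$, the form $F$ is integral in these coordinates, $b_0$ is primitive, and
the equations of $E$ and $S_{b_0}$ have smooth reduction.

For each $w \in \Sigma_1$ there is a non-empty open set
$\Omega_w \subset \PP^{n-2}(L_w)$ on which $S_b$ is smooth and $\Delta \sim \Delta'$
on $S_b$. For $w$ above $\Sigma$ this holds because $\Pi$ is split, and for the other
$w$ it is Lemma~\ref{lem:almostall}. By weak approximation there is an $L$-point
$b_1 \ne b_0$ that lies in every $\Omega_w$, such that the line $\Lambda$ joining
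$b_0$ to $b_1$ is a Lefschetz line.

Every geometric member of the pencil $(S_b)_{b \in \Lambda}$ is smooth or has a
single node. The same is therefore true of the reduction of the pencil at every place
outside $\Sigma_1 \cup \Sigma_2$, for some finite set $\Sigma_2$ disjoint from
$\Sigma_1$. For $w \in \Sigma_2$ let $\Omega_w$ be the set of points with the same
reduction as $b_0$. Then $\Lambda(L_w)$ meets $\Omega_w$ for every
$w \in \Sigma_1 \cup \Sigma_2$. Hilbert's irreducibility theorem is compatible with
weak approximation \cite[Section 3.5]{Serre}. By Lemma~\ref{lem:monodromy} we can
thus find $b \in \Lambda(L)$ that lies in all these sets $\Omega_w$, such that
$S=S_b$ is smooth and has Galois group $W$.

By construction $\Delta \sim \Delta'$ on $S_w$ for $w \in \Sigma_1$. Let
$w \notin \Sigma_1$. The reduction of $S$ at $w$ is mild. Its plane section $t=0$ is
the reduction of $E$, which is smooth, and so contains no singular point of the
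surface. Hence $\Delta \sim \Delta'$ on $S_w$ by Lemma~\ref{lem:mild}. Now
Lemma~\ref{lem:weyl} gives $\Delta \sim \Delta'$ on $S$, and therefore on $X_L$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

We first explain how to pass from zero-cycles to triples. Let $C$ be a smooth,
projective, geometrically integral curve, and let $C^{(j)}$ be its $j$-th symmetric
power. Let $D$ be an effective divisor with geometric points $p_1,\dotsc,p_m$, listed
with multiplicity. We write $\sigma_j(D)$ for the zero-cycle on $C^{(j)}$ whose
geometric points are the $\binom{m}{j}$ divisors $\sum_{i \in I}p_i$ with
$\lvert I \rvert=j$.

\begin{lem}\label{lem:sigma}
Let $D^+$, $D^-$ be effective divisors with $D^+-D^- \in 6N\Pic(C)$. Then
$\sigma_3(D^+)-\sigma_3(D^-) \in N\CH_0(C^{(3)})$.
\end{lem}
\begin{proof}
Addition of divisors makes $\bigoplus_{j \ge 0}\CH_0(C^{(j)})$ a commutative graded
ring. Let $R$ be its quotient by the terms of degree at least $4$, and let $R_+$ be
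the part of $R$ of positive degree. Put $\sigma=1+\sigma_1+\sigma_2+\sigma_3$. Then
$\sigma(D+D')=\sigma(D)\sigma(D')$.

The cycle $\sigma_j(D)$ is obtained by pulling back the point $D$ along the finite
flat morphism $C^{(j)} \times C^{(m-j)} \to C^{(m)}$ and projecting to $C^{(j)}$.
Linearly equivalent effective divisors lie on a line in $C^{(m)}$, so $\sigma(D)$
depends only on the class of $D$. Thus $\sigma$ extends to a homomorphism
$\Pic(C) \to 1+R_+$, and
\[
\sigma(D^+)=\sigma(D^-)(1+a)^{6N}
\]
for some $a \in R_+$. Finally $a^4=0$, and $N$ divides $\binom{6N}{i}$ for
$i=1,2,3$.
\end{proof}

Suppose that $\iota : C \to X$ is a morphism over $k$. Let $U \subset C^{(3)}$ be the
Zariski open set of divisors whose image consists of three points spanning a general
plane. A closed point $u \in U$ gives a plane $\Pi_u$ over $k(u)$, and an effective
divisor $\Delta_u$ of degree $3$ on $\Pi_u \cap X$. Call $u$ \emph{admissible} if
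$\Pi_u$ is split at every place of $k(u)$ above $\Sigma$.

\begin{lem}\label{lem:admissible}
Suppose $U$ is non-empty. Let $\zeta \in \CH_0(C^{(3)})$ be divisible by $N_0$ over
$k_v$ for every $v \in \Sigma$. Then $\zeta$ is an integral combination of admissible
points.
\end{lem}
\begin{proof}
Apply Proposition~\ref{prop:curve} to $V=C^{(3)}$, with $\Xi$ a closed point of $U$.
We obtain a curve $B \to C^{(3)}$ that meets $U$, and a divisor $D$ on $B$ that
represents $\zeta$ and lies in $N_0\Pic(B_v)$ for all $v \in \Sigma$. We may write
$D=(D+N_0A)-N_0A$ with $A$ of large degree, and treat the two terms separately. So we
may suppose that $D$ has degree as large as we please.

Over some non-empty Zariski open $B^\circ \subset B$ that maps to $U$, there is a
family of smooth surface sections through the corresponding planes. Let
$\rho : B' \to B$ be the normalization of $B$ in the splitting field of the lines on
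the generic surface. It is \'etale over $B^\circ$, and its degree $m$ divides $N_0$.
If a point of $B^\circ$ over a local field lifts to $B'$, then its plane is split.

Let $v \in \Sigma$ and write $D \sim my=\rho_*\rho^*y$ on $B_v$. The divisor
$\rho^*y$ is very ample, since it has large degree on each geometric component of
$B'_v$. A general member of $\lvert \rho^*y \rvert$ is therefore reduced, lies over
$B^\circ$, and has no two geometric points in the same fibre of $\rho$. Its image is a
reduced divisor $D_v \sim D$, supported on $B^\circ$, over which $\rho$ has a section.
As $\rho$ is \'etale over $B^\circ$, all divisors close to $D_v$ have the same
properties. By weak approximation in the projective space $\lvert D \rvert$, there is
a member defined over $k$ that is close to every $D_v$. Its closed points are
$L$-points of $U$, for various $L/k$, whose planes are split at all places of $L$
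above $\Sigma$.

It remains to arrange that each such $L$ is the residue field of the image point in
$U$. If $B \to C^{(3)}$ is birational onto its image, we simply remove from $B^\circ$
the finitely many points where it is not an isomorphism onto the image. Now $B$ was
constructed as a complete intersection of large degree in $C^{(3)} \times \PP^1$
through a finite subscheme, and the last step of that construction allows us to
choose its equations in any non-empty Zariski open set. A general such curve is
birational onto its image in $C^{(3)}$. Indeed, pairs of distinct points in a fibre
of the projection form a family of dimension $5$, and away from the finite subscheme
each pair imposes $6$ conditions on the three equations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hasse}]
Let $z \in A_0(X)$ vanish over $k_v$ for all $v \in \Sigma$. Choose a finite set $\Xi$
of closed points that contains a reduced section of $X$ by a $k$-line, and that has
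three geometric points spanning a general plane. Apply Proposition~\ref{prop:curve}
with $V=X$ and $N=6N_0$ to obtain $\iota : C \to X$ and $D$. By the choice of $\Xi$,
the set $U$ is non-empty and $C$ has an effective divisor $\Theta$ of degree $3$.

Write $D=D^+-D^-$ with $D^{\pm}$ effective, both of degree $m$ say. After adding
$11D^-+\Theta$ to both, we may suppose that they have degree $12m+3$. Put
\[
\zeta=\sigma_3(D^+)-\sigma_3(D^-) \in \CH_0(C^{(3)}).
\]
Then $\zeta$ has degree $0$. By Lemma~\ref{lem:sigma} it is divisible by $N_0$ over
$k_v$ for all $v \in \Sigma$.

The universal divisor and $\iota$ define a homomorphism
$\psi : \CH_0(C^{(3)}) \to \CH_0(X)$. Each geometric point of $D^{\pm}$ belongs to
$\binom{12m+2}{2}$ triples, so by Lemma~\ref{lem:six}
\[
\psi(\zeta)=(6m+1)(12m+1)\,z=z.
\]
On the other hand, if $u$ is admissible then Proposition~\ref{prop:triple} gives
\[
\psi(u)=\Nm_{k(u)/k}(\Delta_u)=\deg(u)\,h.
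\]
By Lemma~\ref{lem:admissible} we conclude that $z=\deg(\zeta)\,h=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:hasse} it is enough to show that each $A_0(X_v)$ is finite. If
$X(k_v) \ne \emptyset$ this is Theorem~\ref{thm:local}. Otherwise $v$ is a finite
place that does not lie above $3$. The group $A_0(X_v)$ is killed by $6$. Its
$2$-primary part is finite by Theorem~\ref{thm:local}, and its $3$-primary part is
finite by Theorem~\ref{thm:SS}. Thus $A_0(X)$ is finite.

Now let $n=3$. We have $\CH^0(X)=\CH^1(X)=\Z$, and we have just dealt with $\CH^3(X)$.
Over $\overline{k}$, the $1$-cycles of degree $0$ are algebraically trivial, and the
Abel--Jacobi map identifies their Chow group with the $\overline{k}$-points of the
intermediate Jacobian \cite{BS}. This abelian variety has a model over $k$ for which
the identification is Galois equivariant \cite{ACV}. By the Mordell--Weil theorem the
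image of $\CH^2(X)$ in $\CH^2(X_{\overline{k}})$ is finitely generated. The kernel is
a torsion group. Colliot-Th\'el\`ene and Raskind \cite{CTR} show that the torsion
subgroup of $\CH^2$ is finite for a smooth projective variety over a number field with
$H^2(\cO)=0$, and this applies to $X$. Hence the Chow ring is a finitely generated
group. So is $K_0(X)$, since the graded pieces of its filtration by codimension of
support are quotients of the Chow groups.
\end{proof}

\end{document}
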